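\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\MK}{{\mathbb M}}
\newcommand{\RP}{{\mathbb R}P}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Free involutions on Kervaire manifolds]{Brown-Kervaire forms and free involutions on Kervaire manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kervaire manifold of dimension $n$ carries a free involution if and only if $n+2$ is a power of $2$. In these dimensions the involution can be taken to be PL and orientation preserving. This answers a question of Crowley and Hambleton, who constructed such involutions for $n\le 126$ from elements of Kervaire invariant one.

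The orbit space is built from Mahowald's maps of Brown-Gitler spectra. A Brown-Kervaire pairing identifies its double cover, and an invariance property of Brown-Kervaire forms shows that it has the homotopy type of a manifold.
\end{abstract}
\maketitle

\section{Introduction}

Let $m$ be odd. The {\it Kervaire manifold} $\MK^{2m}$ is the closed PL manifold obtained by plumbing two copies of the tangent disc bundle of $S^m$ and coning off the boundary \cite{K}. For $m=1,3,7$ it is $S^m\times S^m$. For the other values of $m$ it has the cohomology ring of $S^m\times S^m$, but its Kervaire form
$$q: H^m(\MK^{2m};\Z_2)\to \Z_2$$
equals $1$ on all three nonzero classes. It is smoothable only when $2m\in\{2,6,14,30,62,126\}$, by Browder \cite{Bd} and Hill, Hopkins and Ravenel \cite{HHR}.

Crowley and Hambleton \cite{CH} studied free actions of finite groups on $\MK^{2m}$. They proved that a group of odd order acts freely if and only if it acts freely on $S^m\times S^m$. For involutions they obtained the following results.
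\begin{itemize}
\item If $m+1$ is not a power of $2$, there is no free involution, since $\MK^{2m}$ is then not a topological boundary \cite{BMM}.
\item If $\pi^s_{m-1}$ contains an element of order two and Kervaire invariant one, there is a free orientation preserving PL involution.
\end{itemize}
The second result applies for $2m=30,62,126$. It applies for $2m=254$ only if the element of Lin, Wang and Xu \cite{LWX} can be chosen of order two, and by \cite{HHR} it applies in no higher dimension. Crowley and Hambleton ask whether $\MK^{2m}$ has a free orientation preserving PL involution when $2m=2^{j+1}-2\ge 254$ \cite[Question 1.3]{CH}. We show that it always does.

\begin{thm}\label{T:main}
For $m$ odd, the following are equivalent.

\noindent (a) $m+1$ is a power of $2$.

\noindent (b) $\MK^{2m}$ admits a free orientation preserving PL involution.

\noindent (c) $\MK^{2m}$ admits a free topological involution.
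\end{thm}

To describe what replaces the elements of Kervaire invariant one, we need a definition. Let $L$ be the canonical real line bundle. For an integer $c$, let $T_c$ be the Thom spectrum over $\RP^{m+1}$ of the virtual bundle
$$(c-m-1)(L-1)-1 .$$
It has one cell in each dimension from $-1$ to $m$.

\begin{defn}\label{D:hopf}
A stable map $T_c\to S^0$ is a {\it Hopf map} if its mapping cone has a mod $2$ cohomology class $\iota$ of degree $0$, nonzero on $S^0$, such that
$$Sq^i\iota=0\quad (0<i\le m),\qquad Sq^{m+1}\iota\ne 0 .$$
\end{defn}

Theorem \ref{T:main} rests on the next two results.

\begin{thm}\label{T:constr}
Let $m=2^j-1\ge 15$, and let $c$ be an even integer with $\binom{c}{m+1}$ odd. If $T_c$ has a Hopf map, then $\MK^{2m}$ admits a free orientation preserving PL involution.
\end{thm}

\begin{prop}\label{T:hopf}
For every $m=2^j-1\ge 15$, the spectrum $T_{-2}$ has a Hopf map.
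\end{prop}

\begin{rem}
Proposition \ref{T:hopf} is essentially Mahowald's construction of the family $\eta_j$ \cite{M}; compare Hunter and Kuhn \cite{HK}. We include a proof because we need all the Steenrod squares of $\iota$.
\end{rem}

\begin{rem}
For $c$ even, the top two cells of $T_c$ form a Moore spectrum. An element of $\pi^s_{m-1}$ of order two and Kervaire invariant one extends over it and gives a Hopf map \cite{BJM}. This is the case treated in \cite{CH}. From that paper we take the plan of gluing the orbit space along a sphere bundle over $\RP^m$, the condition on the bundle, and the final surgery step. There the gluing is altered on the top cell only. Here it is altered over the whole of $\RP^m$.
\end{rem}

The method is that of Brown \cite{Br}, which Fang and Pan \cite{FP} adapted for their secondary forms. One pushes a stable homotopy class into an Eilenberg-MacLane space to obtain a function on cohomology. One then uses a short tower of Eilenberg-MacLane spectra to show that certain changes of the normal data leave this function unchanged (cf.\ \cite[Theorems 1.6 and 2.7]{FP}). We use the first step to recognize the double cover of our complex, and the second to find a PL structure on it.

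\begin{rem}
Question 1.3 of \cite{CH} has a second part, about free actions of $\Z_2\times\Z_2$. We do not settle that part.
\end{rem}

In $\S$\ref{S:2} we define a Brown-Kervaire pairing, state two theorems needed later, and deduce Theorem \ref{T:main}.

In $\S$\ref{S:3} we collect the stable homotopy theory and prove Proposition \ref{T:hopf}.

The theorems of $\S$\ref{S:2} are proved in $\S$\ref{S:4}, and Theorem \ref{T:constr} in $\S$\ref{S:5}.

\section{A Brown-Kervaire pairing of split complexes}\label{S:2}

Unless coefficients are shown, cohomology is taken mod $2$ and homology is integral. We use the following notation.

\noindent (i) $K_l=K(\Z_2,l)$ and $u=w_1(L)$. A tilde denotes pull back to the double cover, in particular along $S^m\to \RP^m$.

\noindent (ii) If $C$ is a fibration of pointed spaces or of spectra over $A$, then $C/A$ is its total space with the base section collapsed, that is, its homotopy colimit. For a virtual bundle $\zeta$ over $A$, $S^\zeta$ is the fibrewise one point compactification, based at infinity, and $A^\zeta=S^\zeta/A$.

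\noindent (iii) For a closed smooth manifold $A$ we put $\nu_A=-TA$, and $\alpha_A\in\pi_0(A^{\nu_A})$ is the Pontryagin-Thom class. The $S$-dual of $A^\zeta$ is $A^{\nu_A-\zeta}$ \cite{At}.

\noindent (iv) Let $\bar H$ be the fibre of the unit $S^0\to H\Z_2$. A stable map $E\to E'$ has {\it filtration $\ge s$} if it lifts to $\bar H^{\wedge s}\wedge E'$. Equivalently, it is a composite of $s$ maps which vanish in mod $2$ homology. This property is preserved by smash products and by $S$-duality.

\medskip

Our starting point is the following result of Brown \cite[\S 1]{Br}.

\begin{prop}\label{P:brown}
$\pi^s_{2l}(K_l)\cong\Z_2$. An element $\beta$ of this group is nonzero if and only if $Sq^{l+1}$ of the fundamental class is nonzero in the stable complex $K_l\cup_\beta e^{2l+1}$.
\end{prop}

Let $m\ge 15$. We call an $(m-1)$-connected finite complex $Z$ {\it split} if it is stably a wedge of spheres of dimensions $m$ and $2m$.

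\begin{defn}\label{D:pairing}
Let $Z$ be split, $z\in H^m(Z)$ and $e\in H_{2m}(Z)$. Choose $\beta\in\pi^s_{2m}(Z)$ with Hurewicz image $e$, regard $z$ as a map $Z\to K_m$, and put
$$b_Z(z,e)=z_*\beta\in\pi^s_{2m}(K_m)=\Z_2 .$$
\end{defn}

Two choices of $\beta$ differ by a sum of composites $S^{2m}\to S^m\to Z$, in which the second map is a map of spaces. Such a composite is killed by $z_*$, by Proposition \ref{P:brown} and the theorem of Adams on Hopf invariant one \cite{Ad}. Hence $b_Z$ is well defined. It is natural in $Z$ and additive in $e$. For $Z=\MK^{2m}$, with $e$ the fundamental class, it is the Kervaire form.

On a double cover this pairing can be computed from stable data. Let $C$ be a fibration of pointed spaces over $\RP^m$, whose fibre $F$ has the homotopy type of a finite wedge of $m$-spheres. Assume that the fundamental group acts trivially on $H^m(F)$. Assume also that the fibrewise suspension spectrum of $C$ extends to a fibration of spectra $\hat C$ over $\RP^{m+1}$. Put
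$$Z=C/\RP^m,\qquad \tilde Z=\tilde C/S^m,\qquad \hat Z=\hat C/\RP^{m+1}.$$
Restriction to a fibre identifies $H^m$ of all three with $H^m(F)$. Moreover $H^*(\hat Z)=H^*(\RP^{m+1})\otimes H^m(F)$ and $H_{2m}(\tilde Z)=H_m(F)$. So there is an endomorphism $\Phi$ of $H^m(F)$ with
$$Sq^{m+1}z=u^{m+1}\Phi(z)\quad\text{in } H^{2m+1}(\hat Z).$$

\begin{thm}\label{T:cover}
The complex $\tilde Z$ is split, and $b_{\tilde Z}(z,e)=\langle\Phi(z),e\rangle$ for all $z\in H^m(F)$ and $e\in H_m(F)$.
\end{thm}

The second theorem provides PL structures. If $Y$ is a pointed connected complex, a stable map $h:Y\to S^0$ determines a map $1+h$ from $Y$ to $SG$, the degree one component of $\Omega^\infty S^\infty$.

\begin{thm}\label{T:PL}
Let $r\ge 6$. Let $Y$ be a finite $(r-1)$-connected complex of dimension at most $2r+1$, such that $2H^{4i}(Y;\Z)=0$ for all $i>0$. If $h:Y\to S^0$ has filtration $\ge 3$, then the composite
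$$Y\xrightarrow{\,1+h\,} SG\longrightarrow G/PL$$
is null homotopic.
\end{thm}

\begin{rem}
The part of Theorem \ref{T:PL} that concerns Kervaire obstructions is a variant of results in \cite{Bd} and \cite{BMM}. For signature obstructions we use integral lifts of Wu classes, as in \cite{BM} and \cite{HS}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{T:main}]
Clearly (b) implies (c), and (c) implies (a) by \cite[Theorem A]{CH}. Assume (a). If $m=1,3,7$, take the antipodal map on one factor of $S^m\times S^m$. If $m\ge 15$, note that $\binom{-2}{m+1}=m+2$ is odd. Then (b) follows from Proposition \ref{T:hopf} and Theorem \ref{T:constr} with $c=-2$.
\end{proof}

\section{Some results from stable homotopy theory}\label{S:3}

We first construct the Hopf maps. Then we bound the filtration in certain bordism groups.

\begin{proof}[Proof of Proposition \ref{T:hopf}]
We may localize at $2$, because an odd multiple of a Hopf map is a Hopf map. Put $k=2^{j-1}$, so that $m=2k-1$. We use the following facts.

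\noindent (1) $H_*(\Omega^2S^3;\Z_2)=\Z_2[x_1,x_3,x_7,\dots]$. The homology suspension kills decomposables and takes $x_{2^i-1}$ to the generator of $H_{2^i}(\Omega S^3;\Z_2)$. Give $x_{2^i-1}$ the weight $2^{i-1}$. The homology of the $k$-th stage $F_k$ of the May filtration is spanned by the monomials of weight at most $k$ \cite{CLM}. The quotient map $F_k\to D=F_k/F_{k-1}$ has a stable section \cite{Sn}.

\noindent (2) $D$ is stably equivalent to $\Sigma^kB(k/2)$, where $B(k/2)$ is the Brown-Gitler spectrum \cite{BP}.

\noindent (3) For every CW complex $A$, the map $B(k/2)_i(A)\to H_i(A;\Z_2)$ is onto for $i\le k+1$ \cite{BG}.

By (1), the reduced cohomology of $D$ lies in degrees $k,\dots,m$. It has a single nonzero class $a$ in degree $k$, and a single nonzero class $t$ in degree $m$, dual to $x_m$.

Let $\Omega S^3\to BU$ be the loop map which extends a generator of $\pi_2(BU)$. Its pull back to $(S^2)^k$ is the sum of the $k$ Hopf bundles, so its class $w_{2k}$ is nonzero. Pull this stable bundle back along the evaluation $\Sigma\Omega^2S^3\to\Omega S^3$. Since the base is now a suspension, the Thom spectrum is the mapping cone of a stable map $\Omega^2S^3\to S^0$. Let $\gamma:D\to S^0$ be the restriction of this map.

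In the cone of $\gamma$, the square $Sq^i$ of the bottom class is the restriction to $D$ of the cohomology suspension of $w_i$. The only indecomposable of $H_*(\Omega^2S^3;\Z_2)$ in degrees $k,\dots,m$ is $x_m$. Hence this square is zero for $0<i\le m$, and it is the suspension of $t$ for $i=m+1$.

By (2) and (3) there is a class $\beta\in\pi^s_{2k}(D\wedge\RP^{m+2})$ with $\langle a\otimes u^k,\beta\rangle=1$. Now $u^k=\theta u$ for $\theta=Sq^{k/2}\cdots Sq^2Sq^1$. Let $\chi$ be the conjugation of the Steenrod algebra. Since $\beta$ is spherical,
$$\langle\chi(\theta)a\otimes u,\beta\rangle=\langle a\otimes\theta u,\beta\rangle=1 .$$
The class $\chi(\theta)a$ has degree $m$, so it equals $t$.

The space $\RP^{m+2}$ is the Thom space of $L$ over $\RP^{m+1}$. Its $S$-dual is therefore the Thom spectrum of $1-(m+3)L$, whose $(m+1)$-fold suspension is $T_{-2}$. Thus $\beta$ is dual to a map $f:T_{-2}\to D$ with $f^*t\neq 0$. The composite $\gamma f$ is a Hopf map.
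\end{proof}

\begin{lem}\label{L:two}
A stable map $f:E\to S^0$ has filtration $\ge 2$ if and only if its cone has a class $\iota$ of degree $0$, nonzero on $S^0$, with $Sq^i\iota=0$ for all $i>0$.
\end{lem}

\begin{proof}
Classes $\iota$ which are nonzero on $S^0$ correspond to lifts $E\to\bar H$ of $f$. The cohomology of $\Sigma\bar H$ is the augmentation ideal of the Steenrod algebra, and the lift sends an operation $\theta$ in this ideal to $\theta\iota\in H^*(\Sigma E)$. Finally, $f$ has filtration $\ge2$ exactly when some lift vanishes in cohomology.
\end{proof}

Define the Wu classes of a stable spherical fibration by $\chi(Sq^i)U=v_iU$, where $U$ is the Thom class. For the Spivak fibration these are the usual Wu classes of a Poincar\'e complex. For $l\ge 3$ we consider two principal fibrations:

\noindent (a) $B\to BO$, with fibre $K_l$ and $k$-invariant $v_{l+1}$;

\noindent (b) $B'\to BSO$, with fibre $K(\Z,l)$ and $k$-invariant the integral Bockstein of $v_l$.

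Let $MB$ and $MB'$ be their Thom spectra. We write $E/2$ for the smash product of $E$ with the mod $2$ Moore spectrum.

\begin{lem}\label{L:wu}
(i) Every element of filtration $\ge3$ in $\pi_{2l}(MB)$ or in $\pi_{2l}(MB'/2)$ is zero.

\noindent (ii) Every element of filtration $\ge 2$ in $\pi_{2l}(MB\wedge K_l)$ is zero.
\end{lem}

\begin{proof}
Let $F_1$ be the fibre of $MB\to MO$. Then $\Sigma F_1$ is the homotopy colimit over $BO$ of the suspended fibres $\Sigma K_l$, twisted by the universal bundle. The $k$-invariant, together with its null homotopy on $B$, defines a map
$$F_1\to MO\wedge\Sigma^lH\Z_2 .$$
Over each point of $BO$ this is the canonical map $\Sigma^\infty K_l\to\Sigma^lH\Z_2$. By the Freudenthal theorem the fibre of the latter is $(2l-1)$-connected, and its $\pi_{2l}$ is $\pi^s_{2l}(K_l)=\Z_2$. Hence the fibre $F_2$ of the displayed map is $(2l-1)$-connected, and $\pi_{2l}(F_2)$ is killed by $2$.

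Consider a composite $S^{2l}\to E_2\to E_1\to MB$ of three maps which vanish in mod $2$ homology. The spectra $MO$ and $MO\wedge H\Z_2$ are wedges of suspensions of $H\Z_2$. So $E_1\to MB$ lifts to $F_1$, and then $E_2\to E_1\to F_1$ lifts to $F_2$. The composite $S^{2l}\to E_2\to F_2$ vanishes in mod $2$ homology, so it is null by the Hurewicz theorem.

For $B'$, make the same construction with $MSO$ and $H\Z$, and smash it with the Moore spectrum. Both $MSO/2$ and $MSO\wedge H\Z/2$ are wedges of suspensions of $H\Z_2$. The last fibre is again $(2l-1)$-connected, with $\pi_{2l}$ killed by $2$. So the same argument completes (i).

For (ii), $MO\wedge K_l$ is a wedge of suspensions of $H\Z_2$, and $F_1\wedge K_l$ is $(2l-1)$-connected with $\pi_{2l}$ killed by $2$. One lifting is therefore enough.
\end{proof}

\section{Proofs of Theorems \ref{T:cover} and \ref{T:PL}}\label{S:4}

\begin{proof}[Proof of Theorem \ref{T:cover}]
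Trivialize $\hat C$ over the characteristic disc $D^{m+1}$ of the top cell of $\RP^{m+1}$. This gives a stable equivalence $\tilde Z\simeq S^m_+\wedge F$, so $\tilde Z$ is split. It also exhibits $\hat Z$ as the stable homotopy pushout of
$$D^{m+1}_+\wedge F\longleftarrow \tilde Z\xrightarrow{\ \pi\ } Z,$$
where $\pi$ is the natural map of spaces.

For $e\in H_m(F)$ let $\beta_e=[S^m]\wedge e\in\pi^s_{2m}(\tilde Z)$. This class has Hurewicz image $e$, and it dies in $D^{m+1}_+\wedge F$. We obtain a stable map
$$Z\cup_{\pi\beta_e}e^{2m+1}\longrightarrow\hat Z,$$
and a class $u^{m+1}z'$ takes the value $\langle z',e\rangle$ on the new cell. So the value of $Sq^{m+1}z$ on this cell is $\langle\Phi(z),e\rangle$. By Proposition \ref{P:brown} and naturality, the same value is $z_*\pi_*\beta_e=b_{\tilde Z}(z,e)$.
\end{proof}

For the next proof we recall the structure of $G/TOP$ at the prime $2$; see \cite{MS} and \cite[Chapter 4]{MM}. A {\it $\Z_2$-manifold} $(A,Q)$ is a compact oriented manifold $A$ whose boundary is identified with two copies of a closed oriented manifold $Q$. Maps and structures on $A$ are required to agree on the two copies. There are classes
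$$k_{4i-2}\in H^{4i-2}(G/TOP),\qquad \ell_{4i}\in H^{4i}(G/TOP;\Z_{(2)})$$
with the following properties.

\noindent (S1) They define a $2$-local equivalence from $G/TOP$ to a product of Eilenberg-MacLane spaces.

\noindent (S2) Let $A$ be a closed smooth $(4i-2)$-manifold, not necessarily orientable, and let $g:A\to G/TOP$. If $g^*k_{4a-2}=0$ for $a<i$, then $\langle g^*k_{4i-2},[A]\rangle$ is the Kervaire invariant of the corresponding normal map.

\noindent (S3) Let $(A,Q)$ be a smooth $\Z_2$-manifold of dimension $4i$, and let $g:A\to G/TOP$. Suppose that all $g^*k_{4a-2}$ vanish and that $g^*\ell_{4a}=0$ for $a<i$. If $g$ is represented by a normal map $(A',Q')\to(A,Q)$ for which $Q'\to Q$ is a homotopy equivalence, then
$$\langle g^*\ell_{4i},[A]\rangle=\tfrac18(\sign A'-\sign A) \pmod 2 .$$

We also recall that a map $g:A\to SG$ acts on the Thom spectrum $A^{\nu_A}$. The class $g\cdot\alpha_A$ is represented by a degree one map $f:A'\to A$, covered by a stable bundle map $\bar f:\nu_{A'}\to\nu_A$. Up to a sign convention, which is irrelevant here, the normal invariant of $(f,\bar f)$ is the image of $g$ \cite[\S 2]{MTW}. The same construction applies to $\Z_2$-manifolds.

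\begin{proof}[Proof of Theorem \ref{T:PL}]
Write $g=1+h$. Since $Y$ is $5$-connected, we may replace $G/PL$ by $G/TOP$. By the hypothesis on $H^{4i}(Y;\Z)$ and obstruction theory, $[Y,G/TOP]$ is a finite $2$-group. By (S1) it suffices to prove that $g^*k_{4i-2}=0$ and $g^*\ell_{4i}=0$ for all $i$.

\medskip
{\it Step 1: the classes $k_{4i-2}$.} Suppose that $2l=4i-2$ is the least degree with $g^*k_{2l}\neq0$. By Thom's theorem there is a closed smooth manifold $A^{2l}\to Y$ on which this class is nonzero. Let $f:A'\to A$ be the normal map defined by $g$. Its Kervaire invariant is $1$, by (S2).

Since $v_{l+1}(A)=0$, we can choose a $B$-structure on $A$. Pull it back to $A'$ by $\bar f$. The difference $[A']-[A]\in\pi_{2l}(MB)$ is the image under $1\wedge h$ of the reduced bordism class of $A\to Y$. It has filtration $\ge 3$, so $[A']=[A]$ by Lemma \ref{L:wu}(i). In the same way, Lemma \ref{L:wu}(ii) gives
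\begin{equation}\label{E:same}
[A',f^*z]=[A,z]\in\pi_{2l}(MB\wedge K_l)\quad\text{for all } z\in H^l(A).
\end{equation}

Brown \cite{Br} constructs a homomorphism $\pi_{2l}(MB\wedge K_l)\to\Z_4$, and defines a quadratic function $\phi_A$ by applying it to $[A,z]$. The generalized Arf invariant $K(A)\in\Z_8$ of $\phi_A$ depends only on the $B$-bordism class of $A$.

Now $H^l(A')$ is the orthogonal sum of $f^*H^l(A)$ and the surgery kernel. On the first summand $\phi_{A'}$ agrees with $\phi_A$, by \eqref{E:same}. On the second it is twice the Kervaire form of the normal map. Since $K$ is additive, $K(A')=K(A)+4$. This contradicts $[A']=[A]$.

\medskip
{\it Step 2: the classes $\ell_{4i}$.} Suppose that $2l=4i$ is the least degree with $g^*\ell_{2l}\ne0$. Then $8\le 2l\le 2r$. As $2H^{2l}(Y;\Z)=0$, the class is nonzero mod $2$.

Every element of $H_{2l}(Y;\Z_2)$ comes from $\pi_{2l}(MSO/2\wedge Y)$. The cofibre of $MB'\wedge Y\to MSO\wedge Y$ is $(l+r)$-connected, and $l+r\ge 2l$. So the element also comes from $\pi_{2l}(MB'/2\wedge Y)$. Hence there is a $\Z_2$-manifold $(A,Q)\to Y$ with a $B'$-structure, on which $g^*\ell_{2l}$ is nonzero. Since $B'\times Y$ is simply connected, we may make $A$ and $Q$ simply connected by surgery.

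Let $f:(A',Q')\to(A,Q)$ be the normal map defined by $g$. Since $\dim Q$ is odd and at least $7$, we may assume that $f:Q'\to Q$ is a homotopy equivalence. By Step 1 and (S3),
\begin{equation}\label{E:eight}
\sign A'-\sign A\equiv 8\pmod{16}.
\end{equation}

Give $A'$ the induced $B'$-structure. As in Step 1, Lemma \ref{L:wu}(i) shows that $(A',Q')$ and $(A,Q)$ are $B'$-bordant. So there is a $B'$-manifold $P$ with $\partial P=Q'\sqcup -Q$ such that the closed $B'$-manifold
$$N=A'\cup(-P\sqcup -P)\cup -A$$
bounds. Let $\hat P$ be the oriented Poincar\'e complex obtained from $P$ by gluing $Q'$ to $Q$ along $f$. Additivity of the signature gives
\begin{equation}\label{E:nov}
\sign A'-\sign A=2\sign P=2\sign\hat P .
\end{equation}

Choose $\lambda\in H^l(B';\Z)$ reducing to $v_l$. The structure map $P\to B'$ descends to $\hat P$. The structure map of $N$ factors through the union of $\hat P$ and $A$ along $Q$, where the two boundary copies of $Q$ in $A$ are identified. Since $f$ has degree one, the image of $[N]$ in this union is $-2[\hat P]$. As $N$ bounds over $B'$, it follows that $\langle\lambda^2,[\hat P]\rangle=0$.

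We claim that $\lambda$ reduces to the Wu class $v_l(\hat P)$. Let $\nu$ be the bundle over $\hat P$ pulled back from $B'$. It is obtained from $\nu_P$ by gluing along $\bar f$. The map $\bar f$ sends $\alpha_{Q'}$ to $g\cdot\alpha_Q$. Hence gluing along $g^{-1}\bar f$ gives a spherical fibration whose top class is spherical, that is, the Spivak fibration of $\hat P$. It differs from $\nu$, up to sign, by the pull back along
$$\hat P\to\Sigma Q_+\to\Sigma Y$$
of the fibration with clutching function $g$. The Thom spectrum of that fibration over $\Sigma Y$ is the cone of $h$. By Lemma \ref{L:two} its Stiefel-Whitney classes vanish, and the claim follows.

Thus $\lambda$ is a characteristic element for the unimodular intersection form of $\hat P$. By van der Blij's lemma,
$$\sign\hat P\equiv\langle\lambda^2,[\hat P]\rangle=0\pmod 8 .$$
Together with \eqref{E:nov}, this contradicts \eqref{E:eight}.
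\end{proof}

\section{Proof of Theorem \ref{T:constr}}\label{S:5}

Fix $m$ and $c$ as in the theorem, and fix a Hopf map $\hat\delta:T_c\to S^0$. Write
$$R=\RP^m,\qquad \hat R=\RP^{m+1},\qquad \tau=TR .$$
Let $\hat\tau$ be the bundle $(m+1)L$ over $\hat R$. Then $\hat\tau|R=\tau\oplus\R$ and $w(\hat\tau)=1+u^{m+1}$. Let $\hat\xi$ be a bundle of rank $m+1$ over $\hat R$ which is stably equivalent to $cL$. By our hypotheses on $c$, it is orientable and $w_{m+1}(\hat\xi)\neq 0$.

\begin{lem}\label{L:bundle}
There is an orientable bundle $\xi$ of rank $m-1$ over $R$ such that $\hat\xi|R\cong\xi\oplus\R^2$ and $\tilde\xi\oplus\R\cong TS^m$.
\end{lem}

\begin{proof}
For dimension reasons $\hat\xi|R$ has a nowhere zero section. Its complement is orientable of odd rank $m$. The Euler class of the complement is thus a torsion element of $H^m(R;\Z)=\Z$, so it vanishes. Hence the complement has the form $\xi\oplus\R$.

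Trivialize $\hat\xi$ over the characteristic disc of the top cell of $\hat R$. The first section becomes a map $S^m\to S^m$, whose degree is odd because $w_{m+1}(\hat\xi)\ne0$. So $\tilde\xi\oplus\R$ is an odd multiple of $TS^m$ in $\pi_m(BSO(m))$. For $m$ odd, twice $TS^m$ is zero in this group.
\end{proof}

We have $T_c=\hat R^{\hat\xi-\hat\tau-1}$. So we may regard $\hat\delta$ as a fibrewise stable map
$$S^{\hat\xi-2}\longrightarrow S^{\hat\tau-1}$$
over $\hat R$. Over $R$ it is a fibrewise stable map $S^\xi\to S^\tau$. The map $\Omega^{m-1}S^m\to\Omega^\infty\Sigma^\infty S^1$ is $m$-connected, and $\dim R=m$. Hence this restriction is the stabilization of a fibrewise pointed map of spaces
$$\delta:S^\xi\longrightarrow S^\tau .$$
Its pull back $\tilde\delta$ is a section of a bundle over $S^m$ with connected fibre $\Omega^{m-1}S^m$. After a homotopy, $\tilde\delta$ is the base section outside a disc. On the disc it is given by an element
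$$\omega\in\pi_m(\Omega^{m-1}S^m)=\pi_{2m-1}(S^m).$$

\begin{lem}\label{L:white}
$\omega$ is the Whitehead square $[\iota_m,\iota_m]$.
\end{lem}

\begin{proof}
The stabilization of $\tilde\delta$ extends over the disc $D^{m+1}$, so it is null. Since $\tilde\xi$ and $\tilde\tau$ are stably trivial, the group of fibrewise stable maps over $S^m$ is $\pi^s_{m-1}$, and the class of $\tilde\delta$ in it is the stabilization of $\pm\omega$. Thus $\omega$ lies in the kernel of $\pi_{2m-1}(S^m)\to\pi^s_{m-1}$, which is $\{0,[\iota_m,\iota_m]\}$. It remains to show that $\omega\ne0$.

Let $C$ and $\hat C$ be the fibrewise mapping cones of $\delta$ and $\hat\delta$. Their fibre is $F\simeq S^m\vee S^m$. Let $U\in H^m(\hat Z)$ be the pull back of the Thom class under $\hat C\to S^{\hat\xi-1}$.

The spectrum $(\hat C\wedge S^{1-\hat\tau})/\hat R$ is the cone of a map $T_c\to\hat R_+$, whose composite with $\hat R_+\to S^0$ is the Hopf map. So it maps to the cone of the Hopf map, by a map which is the identity on the quotient $\Sigma T_c$. Pull back the class $\iota$ of Definition \ref{D:hopf}, and multiply by the Thom class of $\hat\tau-1$. This gives a class $z\in H^m(\hat Z)$. The classes $z$ and $U$ restrict to a basis of $H^m(F)$, so Theorem \ref{T:cover} applies. By the Cartan formula,
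$$Sq(z)=w(\hat\tau)(z+u^{m+1}U)=z+u^{m+1}(z+U).$$
Therefore $\Phi(z)=z+U$, and $\Phi$ is not a scalar.

Suppose that $\omega=0$. Then $\tilde C$ is the fibrewise wedge of $S^{\tilde\tau}$ and $S^{\tilde\xi\oplus\R}$. By Lemma \ref{L:bundle}, $\tilde Z\simeq Z_0\vee Z_0$, where $Z_0$ is the Thom space of $TS^m$. Let $b_0\in\Z_2$ be the value of $b_{Z_0}$ on the generators. By naturality and additivity,
$$b_{\tilde Z}(y,e)=b_0\langle y,e\rangle\quad\text{for all } y\in H^m(F),\ e\in H_m(F).$$
By Theorem \ref{T:cover}, $\Phi$ is then the scalar $b_0$, a contradiction.
\end{proof}

We now build the orbit space. Let $W$ be the disc bundle of $\xi\oplus\R$. It is an orientable smooth $2m$-manifold. Its boundary $V$ is the total space of $S^\xi$, with projection $p:V\to R$ and sections $s_0$ and $s_\infty$.

Let $E=(S^m\times S^m)/\{\pm1\}$, with projections $p_1,p_2:E\to R$. By stereographic projection we identify $p_1:E\to R$ with $S^\tau$, in such a way that the section at infinity is the diagonal. Put
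$$d=p_2\circ\delta:V\to R,\qquad X=W\cup_dR .$$
Since $ds_\infty$ is the identity, $\pi_1(X)=\Z_2$.

\begin{lem}\label{L:X}
$X$ has the homotopy type of a finite oriented Poincar\'e complex of dimension $2m$, and $\tilde X\simeq\MK^{2m}$.
\end{lem}

\begin{proof}
We have $\tilde X=\tilde W\cup_{\tilde d}S^m$, where $\tilde W$ is the tangent disc bundle of $S^m$. If $\tilde d$ is replaced by $\tilde p$, we get the sphere bundle of $TS^m\oplus\R$. By James and Whitehead \cite{JW} this is $(S^m\vee S^m)\cup e^{2m}$, with attaching map $[\iota_1,\iota_2]+[\iota_2,\iota_2]$. Here $\iota_1$ is the section and $\iota_2$ is the fibre, suitably oriented, and we have used $J(TS^m)=[\iota_m,\iota_m]$.

Up to homotopy, $\tilde d$ agrees with $\tilde p$ outside a $(2m-1)$-cell of $\tilde V$, and the difference class on this cell is $\omega$. The attaching map of the top cell of $(\tilde W,\tilde V)$ covers this cell once. By Lemma \ref{L:white}, the top cell of $\tilde X$ is therefore attached by
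$$[\iota_1,\iota_1]+[\iota_1,\iota_2]+[\iota_2,\iota_2].$$
This is the attaching map of the top cell of $\MK^{2m}$.

Finally, $H_{2m}(X)=H_{2m}(W,V)=\Z$, and the transfer of a generator is a fundamental class of $\tilde X$. Duality for $X$ with coefficients in $\Z[\Z_2]$ is thus the same as duality for $\tilde X$.
\end{proof}

Let $\nu=-\tau-\xi$, so that $\nu_V=p^*\nu$. Stably, $\nu$ is a multiple of $L$ plus a trivial bundle. The canonical isomorphism $p_1^*L\cong p_2^*L$ therefore gives stable isomorphisms $p_1^*\nu\cong p_2^*\nu$ and $\nu_V\cong d^*\nu$. Writing $\nu$ also for these pull backs, we have maps of Thom spectra
$$d_*:\ V^\nu\xrightarrow{\ \delta_*\ }E^\nu\xrightarrow{\ p_{2*}\ }R^\nu .$$

\begin{lem}\label{L:three}
The class $d_*\alpha_V\in\pi_0(R^\nu)$ has filtration $\ge3$.
\end{lem}

\begin{proof}
The sections at infinity and the projections $p$, $p_1$ give splittings
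$$V^\nu=R^\nu\vee R^{\nu+\xi},\qquad E^\nu=R^\nu\vee R^{\nu+\tau}.$$
The map $\delta_*$ respects them, because $\delta$ is fibrewise and pointed. Since $V$ bounds $W$ over $R$, the first component of $\alpha_V$ is zero. The second component is $\alpha_R\in\pi_0(R^{-\tau})$. Hence $\delta_*\alpha_V$ lies in $\pi_0(R^{\nu+\tau})=\pi_0(R^{-\xi})$, and it is the $S$-dual of the stable class $\delta:R^{\xi-\tau}\to S^0$.

This stable class is the restriction of the Hopf map to the $(m-1)$-skeleton of $T_c$. In its cone, all $Sq^i\iota$ with $i>0$ vanish. By Lemma \ref{L:two}, $\delta_*\alpha_V$ has filtration $\ge2$.

It remains to see that $p_{2*}:R^{\nu+\tau}\to R^\nu$ vanishes in mod $2$ homology. The source has cells in dimensions $\ge 1-m$, and the target in dimensions $\le 1-m$. In dimension $1-m$ the map is induced by the restriction of $p_2$ to a fibre of $p_1$. That restriction is the covering $S^m\to R$, which has degree $2$.
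\end{proof}

\begin{proof}[Proof of Theorem \ref{T:constr}]
Let $Y=V/s_\infty(R)$ be the Thom space of $\xi$. It is $(m-2)$-connected and has dimension $2m-1$. Since $m\equiv3\pmod4$, the group
$$H^{4i}(Y;\Z)\cong H^{4i-m+1}(R;\Z)\qquad(i>0)$$
is $0$ or $\Z_2$. So $Y$ satisfies the hypotheses of Theorem \ref{T:PL} with $r=m-1$.

The sections $\tilde s_0$ and $\tilde s_\infty$ are homologous in $\tilde V$, so $\tilde d\tilde s_0$ has degree one. Therefore $ds_0:R\to R$ is a homotopy equivalence, and $d_*s_{0*}$ is a self equivalence of $R^\nu$. Put
$$h'=-(d_*s_{0*})^{-1}d_*\alpha_V\in\pi_0(R^\nu).$$
The spectrum $R^\nu$ is the $S$-dual of $Y$. Let $h:Y\to S^0$ be the dual of $h'$. By Lemma \ref{L:three} it has filtration $\ge3$. Let $g$ be the composite $V\to Y\xrightarrow{1+h}SG$.

The collapse $V_+\to Y$ is dual to $s_{0*}:R^\nu\to V^\nu$. Hence $g\cdot\alpha_V=\alpha_V+s_{0*}h'$, and
\begin{equation}\label{E:zero}
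d_*(g\cdot\alpha_V)=0 .
\end{equation}

Let $f:V'\to V$ be a degree one normal map representing $g\cdot\alpha_V$. By \eqref{E:zero}, $V'$ bounds a compact smooth manifold $W'$, over which the map $df:V'\to R$ and its bundle map to $\nu$ extend. By Theorem \ref{T:PL}, the normal invariant of $f$ in $[V,G/PL]$ is trivial. So there is a PL normal bordism $P\to V\times[0,1]$ from the identity of $V$ to $f$. Gluing the three pieces and their bundles, we obtain a degree one PL normal map
$$W\cup_VP\cup_{V'}W'\longrightarrow W\cup(V\times[0,1])\cup_dR\simeq X .$$

Its surgery obstruction lies in $L_{2m}(\Z[\Z_2])$, with trivial orientation character. As $2m\equiv2\pmod 4$, the natural map $L_{2m}(\Z)\to L_{2m}(\Z[\Z_2])$ is an isomorphism \cite[Theorem 13A.1]{W}. The nonzero element of $L_{2m}(\Z)=\Z_2$ is the obstruction of the PL normal map $\MK^{2m}\to S^{2m}$. After a connected sum with this normal map, if necessary, the obstruction vanishes. Thus $X$ is homotopy equivalent to a closed orientable PL manifold $N$.

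By Lemma \ref{L:X}, $\tilde N$ is homotopy equivalent to $\MK^{2m}$. Since $\pi_m(G/PL)=0$, every PL normal invariant of $\MK^{2m}$ comes from $\pi_{2m}(G/PL)$, and so is detected by its surgery obstruction. Also $L_{2m+1}(\Z)=0$. By the surgery exact sequence, $\tilde N$ is PL homeomorphic to $\MK^{2m}$. The covering transformation of $\tilde N\to N$ is the required involution.
\end{proof}

\end{document}
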